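\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\zal}{\mathfrak{z}}
\newcommand{\wt}{\widetilde}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\clsp}{\overline{\operatorname{span}}}

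\title[Simplicity of twisted groupoid algebras]{Simplicity of twisted groupoid
$C^*$-algebras with solvable or linear isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the reduced $C^*$-algebra of a twist over a Hausdorff \'etale groupoid
is simple, provided that the isotropy groups belong to a class containing all virtually
solvable groups and all linear groups of characteristic zero. The twist determines a
canonical commutative subalgebra which meets every nonzero ideal, and the twisted algebra
is simple exactly when the groupoid acts minimally on the spectrum of this subalgebra. For
a group in this class, the twisted algebra has a unique trace exactly when the action is
uniquely ergodic. For virtually solvable linear groups, including all polycyclic groups,
we show that simplicity and uniqueness of the trace are equivalent, and we characterise
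both algebraically. As an application we treat twisted crossed products of higher-rank
graph algebras by quasifree actions of nonabelian groups.
\end{abstract}

\maketitle

\section{Introduction}

A twist can make a groupoid $C^*$-algebra simple. The basic instance is the group $\ZZ^2$,
whose twisted $C^*$-algebras include both $C(\TT^2)$ and the irrational rotation algebras.
So a criterion for simplicity of a twisted groupoid $C^*$-algebra $C^*_r(\Gg;\Sigma)$ has
to describe how the twist $\Sigma$ interacts with the isotropy of $\Gg$.

Kumjian, Pask and Sims \cite{KPS} found such a criterion for the groupoid of a cofinal
$k$-graph. There the interior of the isotropy is a constant bundle of free abelian groups,
and the twist singles out a subgroup $Z_\omega$ of the fibre. They proved that simplicity
is equivalent to minimality of an action of the groupoid on a bundle with fibre
$\widehat{Z}_\omega$. Armstrong, Brownlowe and Sims \cite{ABS} extended this to
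Deaconu--Renault groupoids. These theorems turn a question about a noncommutative algebra
into one about an explicit topological dynamical system. Both depend on the isotropy being
abelian.

For nonabelian isotropy, Armstrong \cite{Arm}, following \cite{BNRSW}, proved that every
nonzero ideal meets the twisted algebra of the interior of the isotropy. But that algebra
usually has no tractable ideal space, and when $\Gg$ is a group it is the whole algebra.
Indeed the problem is already difficult for groups. Kleppner's condition \cite{Kle}
characterises simplicity for nilpotent groups \cite{Packer}, and more generally for
FC-hypercentral groups \cite{BO1}; see \cite{GU} for crossed products by such groups. It
is not sufficient for polycyclic groups such as $\ZZ^2\rtimes\ZZ$. B\'edos and Omland
\cite{BO2} obtained further sufficient conditions and settled several families of solvable
examples; see also \cite{Om}. At the other extreme, every twist over a $C^*$-simple group
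yields a simple algebra \cite{BK}. Untwisted groupoid algebras are treated in
\cite{KKLRU}.

We show here that the theorem of \cite{KPS} holds, in the same form, for every twist over
every Hausdorff \'etale groupoid whose isotropy groups are \emph{admissible}
(Definition~\ref{dfn:adm}). All virtually solvable groups, all linear groups of
characteristic zero, all FC-hypercentral groups and all $C^*$-simple groups are
admissible. We construct a canonical commutative subalgebra
\[
C_0(Y)\subseteq C^*_r(\Gg;\Sigma)
\]
and an action of $\Gg$ on $Y$. Theorem~\ref{thm:main} says that every nonzero ideal meets
$C_0(Y)$, and that $C^*_r(\Gg;\Sigma)$ is simple if and only if the action is minimal. The
groupoid need not be amenable, and its isotropy groups need not be finitely generated or
vary continuously. In particular the theorem decides simplicity of every twisted group
algebra of a solvable group or of a linear group of characteristic zero, and of every
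twisted crossed product of a separable commutative $C^*$-algebra by such a group. If the
isotropy is torsion-free, then $Y$ is a bundle of torsors over compact abelian groups and
the action is affine, just as in \cite{KPS}. For virtually solvable linear groups we can
go further and eliminate the dynamics: Theorem~\ref{thm:linear} shows that there is
exactly one obstruction to simplicity besides Kleppner's, and that simplicity is
equivalent to uniqueness of the trace.

The key idea is borrowed from ring theory. Zalesskii showed that every solvable group has
a characteristic subgroup with finite conjugacy classes whose group ring meets every
nonzero ideal of the whole group ring; see \cite[Chapter~9]{Passman}. We use a variant
$\zal(H)$ of his subgroup. The algebraic proof shortens the support of an element of the
ideal, which cannot be done in a $C^*$-algebra. We work with states instead, and show that
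a state which is canonical on the centre of the twisted group ring of $\zal(H)$ can be
averaged to the canonical trace. The averaging combines an orthogonality argument familiar
from character theory (as in \cite{BO1,LV}) with the boundary technique of
\cite{KK,BKKO,BK}. We then use Baire category to assemble the Zalesskii subgroups of the
isotropy groups into an open subgroupoid and to localise at a generic unit. Localisation
of this kind appears in \cite{BNRSW,Arm}, and Austad and Raum \cite{AR} used the passage
to isotropy groups to detect ideals in $\ell^1$-algebras for polycyclic groups and certain
linear groups.

We do not solve the problem for arbitrary isotropy: Example~\ref{ex:sharp} shows that our
criterion fails if ``solvable'' is weakened to ``locally nilpotent''. Apart from
Remark~\ref{rmk:polycyclic}, we also leave aside the question of which of these simple
algebras are classifiable.

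\medskip

Section~\ref{sec:background} fixes notation and introduces admissible groups. In
Section~\ref{sec:action} we construct $Y$ and the action of $\Gg$ on it, state the main
theorem, and describe $Y$ concretely for abelian or torsion-free isotropy.
Section~\ref{sec:proof} contains the proof, first for groups and then for groupoids.
Section~\ref{s:linear} treats virtually solvable linear groups. In Section~\ref{sec:CP} we
recover the main theorem of \cite{KPS} and extend its application to quasifree actions
from $\ZZ^l$ to all admissible groups. Section~\ref{sec:examples} gives examples.

\section{Background}\label{sec:background}

All groups, other than their extensions by $\TT$, are countable and discrete. All
groupoids $\Gg$ are second-countable, locally compact, Hausdorff and \'etale. We write $X$
for the unit space, $\Gg^x_x$ for the isotropy group at $x\in X$, and $\Ii$ for the
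interior of $\bigcup_x\Gg^x_x$. A statement holds for \emph{generic} $x$ if it holds on a
comeagre subset of $X$. Ideals of $C^*$-algebras are closed and two-sided.

\subsection{Twists and their \texorpdfstring{$C^*$}{C*}-algebras}

A twist is a central extension $X\times\TT\to\Sigma\xrightarrow{q}\Gg$; every continuous
$\TT$-valued $2$-cocycle defines one. We regard $\Sigma$ as the set of unit vectors in the
associated line bundle $L$ over $\Gg$. The continuous compactly supported sections of $L$
form a $*$-algebra $C_c(\Gg;\Sigma)$ with
\[
(fg)(\gamma)=\sum_{\alpha\beta=\gamma}f(\alpha)g(\beta)
\quad\text{and}\quad f^*(\gamma)=f(\gamma^{-1})^*.
\]
For $x\in X$ it acts by convolution on the square-summable sections over $s^{-1}(x)$. Its
completion for these regular representations $\lambda_x$ is $C^*_r(\Gg;\Sigma)$.
Restriction to $X$ extends to a faithful conditional expectation $E$ onto $C_0(X)$, and
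$C_0(X)$ contains an approximate identity. See \cite{Ren} for all of this.

If $\Gg$ is a group $H$, then $E$ is the canonical trace $\tau$, and we write
$\CC[H;\Sigma]$ for $C_c(H;\Sigma)$. For a subgroup $K\le H$ we put $\wt K=q^{-1}(K)$.
This is a group of unitaries spanning $\CC[K;\Sigma]$. We say that a state $\psi$ of
$C^*_r(H;\Sigma)$ is \emph{$K$-invariant} if $\psi(u\,\cdot\,u^*)=\psi$ for all
$u\in\wt K$, and \emph{canonical on $K$} if $\psi(u)=0$ for all $u\in\wt K$ with
$q(u)\ne1$.

For general $\Gg$ and $f\in C_c(\Gg;\Sigma)$, let $f_x\in\CC[\Gg^x_x;\Sigma]$ be the
restriction of $f$ to $\Gg^x_x$. Compressing $\lambda_x$ shows that $f\mapsto f_x$ extends
to a contraction
\[
\vartheta_x:C^*_r(\Gg;\Sigma)\to C^*_r(\Gg^x_x;\Sigma),
\qquad\text{and}\quad \tau(\vartheta_x(a))=E(a)(x).
\]
If $f\in C_c(\Ii;\Sigma)$, then $\lambda_x(f)$ is unitarily equivalent to the direct sum
of the $f_{x'}$ over the orbit of $x$. Hence, for such $f$ and all
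$a\in C^*_r(\Gg;\Sigma)$,
\begin{equation}\label{eq:fibres}
\|f\|=\sup_{x\in X}\|f_x\|,\qquad
\vartheta_x(fa)=f_x\vartheta_x(a),\qquad \vartheta_x(af)=\vartheta_x(a)f_x.
\end{equation}

\subsection{Admissible groups}

The \emph{FC-centre} $\Delta(K)$ of a group $K$ is the subgroup of elements with finite
conjugacy class, and $K$ is an \emph{FC-group} if $\Delta(K)=K$. Torsion-free FC-groups
are abelian \cite[Chapter~4]{Passman}. The upper FC-central series is given by
$\Delta_0(K)=1$ and $\Delta_{\alpha+1}(K)/\Delta_\alpha(K)=\Delta(K/\Delta_\alpha(K))$,
with unions at limit ordinals. Its union $\Delta_\infty(K)$ is the \emph{FC-hypercentre}.
It is the smallest normal subgroup $N$ with $\Delta(K/N)=1$, and $K$ is
\emph{FC-hypercentral} if $\Delta_\infty(K)=K$.

\begin{dfn}\label{dfn:adm}
Let $H$ be a group and let $R$ be its largest amenable normal subgroup. We call $H$
\emph{admissible} if $R/\Delta_\infty(R)$ is virtually solvable and $C^*_r(H/R)$ is
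simple. The case $H=R$ is allowed.
\end{dfn}

Virtually solvable groups, FC-hypercentral groups and $C^*$-simple groups are clearly
admissible. So is any group $H$ that is linear over a field of characteristic zero. Indeed,
$R$ is then virtually solvable by the Tits alternative. The same is true of its Zariski
closure, so $R$ is Zariski closed in $H$, and $H/R$ is linear. A linear group with no
nontrivial amenable normal subgroup is $C^*$-simple \cite{BKKO}.

We will use $C^*$-simplicity through the following consequence of the theorem of Kalantar
and Kennedy \cite{KK} that a $C^*$-simple group has a topologically free boundary action.

\begin{thm}[\cite{KK}]\label{thm:KK}
If $Q$ is a countable group and $C^*_r(Q)$ is simple, then there are a compact $Q$-space
$B$ and a point $\xi\in B$ with trivial stabiliser such that $\delta_\xi$ lies in the
weak$^*$ closure of $Q\nu$ for every probability measure $\nu$ on $B$.
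\end{thm}

\section{An action of the groupoid associated to a twist}\label{sec:action}

We begin with the subgroup that replaces the periodicity group of \cite{KPS}. Let $H$ be
any group, let $R$ be its largest amenable normal subgroup, and put $F=\Delta_\infty(R)$.
Let $A_1/F$ be the union of the solvable normal subgroups of $R/F$, and let
$A_{i+1}=[A_i,A_i]F$. Starting from $D_1=R$, define
\begin{equation}\label{eq:CD}
\begin{split}
C_i&=\{g\in D_i: g\text{ has finitely many $A_i$-conjugates modulo }A_{i+1}\},\\
D_{i+1}&=\{g\in C_i: g\text{ has finitely many $C_i$-conjugates modulo }A_{i+1}\}.
\end{split}
\end{equation}
Since $A_i/A_{i+1}$ is abelian, induction gives $A_i\subseteq C_i\subseteq D_i$. The
\emph{Zalesskii subgroup} of $H$ is
\[
\zal(H)=\Delta\Big(\bigcap_iD_i\Big).
\]
It is an FC-group, and every isomorphism $H\to H'$ carries $\zal(H)$ onto $\zal(H')$. If
$R$ is FC-hypercentral, then $\zal(H)=\Delta(R)$. In particular $\zal(H)=H$ for abelian
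$H$.

The groups $\zal(\Gg^x_x)$ need not vary continuously with $x$. The next lemma shows that
they do so off a meagre set. For the rest of the paper we fix a countable family $\Ss$ of
continuous maps $t:V_t\to\Sigma$, defined on open subsets of $X$, such that
$\bar t=q\circ t$ is a local section of $s:\Ii\to X$ and the open bisections $\bar t(V_t)$
cover $\Ii$.

\begin{lem}\label{lem:bundle}
There is a canonical open subgroupoid $\Dd$ with $X\subseteq\Dd\subseteq\Ii$ such that
$\gamma\Dd_{s(\gamma)}\gamma^{-1}=\Dd_{r(\gamma)}$ for all $\gamma\in\Gg$, and such that
for generic $x$ we have $\Gg^x_x=\Ii_x$ and $\Dd_x=\zal(\Gg^x_x)$.
\end{lem}
\begin{proof}
Since $s$ is a local homeomorphism of second-countable spaces, images and preimages of
meagre sets under $s$ are meagre. The isotropy is closed in $\Gg$, so the complement of
$\Ii$ in it is nowhere dense. Hence $\Gg^x_x=\Ii_x$ for generic $x$.

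We claim that $Z=\bigcup_x\zal(\Ii_x)$ has the Baire property in $\Ii$. A set
$P\subseteq\Ii$ is Borel, or has the Baire property, exactly when the same holds for each
$\bar t^{-1}(P)$. A group-theoretic equation among $\bar t_1(x),\dots,\bar t_n(x)$ defines
an open subset of $X$, and a quantifier over $\Ii_x$ amounts to a union or an intersection
over $\Ss$. So both classes of sets are closed under fibrewise definitions which use
equations, quantifiers over group elements, and countable conjunctions and disjunctions.

An element $g$ lies in $R$ if and only if, for each finite set $S$ of conjugates of $g$
and each $n$, there is a finite set $T$ with $n|ST\setminus T|<|T|$. So the union over $x$
of the subgroups $R\le\Ii_x$ is Borel. An element $g\in R$ lies outside $F$ if and only if
some normal subgroup $N$ of $R$ satisfies $g\notin N$ and $\Delta(R/N)=1$. Coding $N$ by a
subset of $\Ss$ shows that this condition defines an analytic set, and analytic sets have
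the Baire property \cite[Theorem~21.6]{Kechris}. The subgroups $A_i$, $C_i$, $D_i$ and
$\zal$ are obtained from $R$ and $F$ by definitions of the kind described above. This
proves the claim.

Let $\Dd$ be the largest open subset of $\Ii$ for which $\Dd\setminus Z$ is meagre; it
exists by second countability, and it contains $X$. By the claim $Z\setminus\Dd$ is meagre
too. So $\Dd_x=\zal(\Ii_x)$ for generic $x$. The open set $\Dd\Dd^{-1}$ therefore agrees
with $Z$ over a comeagre subset of $X$, and maximality gives $\Dd\Dd^{-1}\subseteq\Dd$.
Finally, conjugation by an open bisection $U$ is a homeomorphism
$\Ii|_{s(U)}\to\Ii|_{r(U)}$ which is an isomorphism on each fibre. So it preserves $Z$,
and hence $\Dd$.
\end{proof}

Now fix a twist $\Sigma$ over $\Gg$. Let $\Cc=\Cc(\Gg;\Sigma)$ be the closure in
$C^*_r(\Gg;\Sigma)$ of the centre of the $*$-algebra $C_c(\Dd;\Sigma)$, and let
$Y=Y(\Gg;\Sigma)$ be the space of characters of $\Cc$. Note that $f\in C_c(\Dd;\Sigma)$ is
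central if and only if each $f_x$ is central in $\CC[\Dd_x;\Sigma]$. Since $\Cc$ contains
$C_0(X)$, each $y\in Y$ restricts to evaluation at a point $p(y)\in X$.

\begin{lem}\label{lem:action}
There is a continuous action of $\Gg$ on $Y$, with anchor map $p$, such that
\begin{equation}\label{eq:action}
(\gamma\cdot y)(c)=y(n^*cn)\qquad(c\in\Cc)
\end{equation}
whenever $s(\gamma)=p(y)$ and $n\in C_c(\Gg;\Sigma)$ is supported in an open bisection
with $|n(\gamma)|=1$. If $J$ is an ideal of $A=C^*_r(\Gg;\Sigma)$, then $J\cap\Cc=C_0(W)$
for an invariant open set $W\subseteq Y$. Conversely, if $W$ is open and invariant, then
$J_W=\clsp\,C_0(W)A$ is an ideal and $J_W\cap\Cc=C_0(W)$.
\end{lem}
\begin{proof}
Let $n$ be supported in an open bisection. Conjugation by $n$ acts on fibres by scalar
multiples of isomorphisms $\CC[\Dd_{r(\gamma)};\Sigma]\to\CC[\Dd_{s(\gamma)};\Sigma]$, so
$n^*\Cc n\subseteq\Cc$. As $nn^*\in C_0(X)$, we have $(n^*cn)(n^*c'n)=(n^*cc'n)(n^*n)$. So
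\eqref{eq:action} defines a character, and it lies over $r(\gamma)$. If $m$ is another
choice of $n$, then $mh=nk$ for some $h,k\in C_c(X)$ of modulus one at $s(\gamma)$, so $m$
gives the same character. The action law and continuity are clear from the formula.

If $c\in J\cap\Cc$ is nonzero at $\gamma\cdot y$, then $n^*cn\in J\cap\Cc$ is nonzero at
$y$. This gives the second assertion. Now let $W$ be open and invariant. For $c\in C_0(W)$
and $n$ as above we have $(nc)(nc)^*\in C_0(W)$, so $nc\in J_W$. Such $n$ span a dense
subspace of $A$, so $J_W$ is an ideal. If $y\notin W$, then any extension of $y$ to a state
of $A$ vanishes on $J_W$ by the Cauchy--Schwarz inequality. Thus $J_W\cap\Cc=C_0(W)$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Gg$ be a second-countable locally compact Hausdorff \'etale groupoid such that
$\Gg^x_x$ is admissible for generic $x$, and let $\Sigma$ be a twist over $\Gg$. Then
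\begin{enumerate}
\item every nonzero ideal of $C^*_r(\Gg;\Sigma)$ has nonzero intersection with the
    commutative subalgebra $\Cc=C_0(Y)$;
\item $C^*_r(\Gg;\Sigma)$ is simple if and only if $\Gg$ acts minimally on $Y$; and
\item $C^*_r(\Gg;\Sigma)$ is prime if and only if any two nonempty invariant open subsets
    of $Y$ intersect.
\end{enumerate}
\end{thm}

We prove this in Section~\ref{sec:proof}. First we explain how to compute $Y$. The
hypothesis of the next result holds whenever the isotropy groups are abelian or
torsion-free.

\begin{prop}\label{prp:compute}
Suppose that $\zal(\Gg^x_x)$ is abelian for generic $x$. Let $\Zz$ be the interior of
\[
\{\gamma\in\Dd: q^{-1}(\gamma)\text{ is central in }\wt\Dd_{s(\gamma)}\}.
\]
Then $\Cc$ is the closure of $C_c(\Zz;\Sigma)$. The points of $p^{-1}(x)$ are the maps
$f\mapsto\chi(f_x)$, where $\chi:\wt\Zz_x\to\TT$ is a homomorphism that restricts to the
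identity on $\TT$, extended linearly. In particular $p^{-1}(x)$ is a torsor over the dual
group of $\Zz_x$. The action is given by $(q(v)\cdot\chi)(u)=\chi(v^{-1}uv)$.
\end{prop}
\begin{proof}
Failure to commute is an open condition, so every $\Dd_x$ is abelian. Hence
$f\in C_c(\Dd;\Sigma)$ is central exactly when it vanishes off $\Zz$. Such an $f$ is a
uniform limit of elements of $C_c(\Zz;\Sigma)$ supported in $\supp f$, which proves the
first assertion. If $p(y)=x$ and $f\in C_c(\Zz;\Sigma)$, then multiplying $f$ by functions
supported near $x$ and using~\eqref{eq:fibres} gives
$|y(f)|\le\sum_{\gamma\in\Zz_x}|f(\gamma)|$. So $y$ factors through $\CC[\Zz_x;\Sigma]$ and
has the stated form. Conversely, each $\chi$ extends to $C^*_r(\Zz_x;\Sigma)$ because
$\Zz_x$ is amenable. The last assertion is a restatement of~\eqref{eq:action}.
\end{proof}

\section{Averaging states over the isotropy}\label{sec:proof}

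We first consider a twist $\Sigma$ over a group $H$. The following two lemmas are
variations on standard arguments; compare \cite{BO1}.

\begin{lem}\label{lem:Bessel}
Let $K,N\le H$, and let $\psi$ be a $K$-invariant state of $C^*_r(H;\Sigma)$ that is
canonical on $N$. If $u\in\wt H$ and infinitely many $K$-conjugates of $q(u)$ lie in one
left coset of $N$, then $\psi(u)=0$.
\end{lem}
\begin{proof}
Choose $\wt K$-conjugates $u_1,u_2,\dots$ of $u$ whose images are distinct elements of that
coset. They are orthonormal for the form $(a,b)\mapsto\psi(b^*a)$, and
$\psi(u_j)=\psi(u)$ for all $j$. Bessel's inequality gives $\sum_j|\psi(u_j)|^2\le1$.
\end{proof}

\begin{lem}\label{lem:hyper}
Let $P\trianglelefteq K\le H$, and define $K_\alpha$ by $K_\alpha/P=\Delta_\alpha(K/P)$. A
$K$-invariant state that is canonical on $K_1$ is canonical on every $K_\alpha$.
\end{lem}
\begin{proof}
We use transfinite induction; limit steps are trivial. If $\alpha\ge1$ and
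$g\in K_{\alpha+1}\setminus K_\alpha$, then $g$ has infinitely many $K$-conjugates, and they
lie in finitely many cosets of $K_\alpha$. So Lemma~\ref{lem:Bessel} applies.
\end{proof}

\begin{prop}\label{prp:radical}
Let $H$ be admissible, with largest amenable normal subgroup $R$. Every $R$-invariant state
$\psi$ of $C^*_r(H;\Sigma)$ that agrees with $\tau$ on $\Cc(H;\Sigma)$ is canonical on $R$.
\end{prop}
\begin{proof}
We first show that $\psi$ is canonical on $\zal=\zal(H)$. Take $u\in\wt\zal$ with
$q(u)\ne1$. If $u$ is $\wt\zal$-conjugate to $zu$ for some $z\in\TT\setminus\{1\}$, then
$\psi(u)=0$. Otherwise the $\wt\zal$-conjugacy class of $u$ maps injectively into the
FC-group $\zal$, so it has finitely many elements, say $m$. Their sum $c$ belongs to
$\Cc(H;\Sigma)$, and $m\psi(u)=\psi(c)=\tau(c)=0$.

We now use the notation of~\eqref{eq:CD}. Since $R/F$ is virtually solvable, $R/A_1$ is
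finite and $A_n=F$ for some $n$. Each $D_i/A_i$ is an FC-group: for $i=1$ it is finite, and
$D_{i+1}/A_{i+1}=\Delta(C_i/A_{i+1})$. It follows that $D_i=D_n$ for $i\ge n$, so
$\zal=\Delta(D_n)$. As $F\subseteq\Delta_\infty(D_n)$ and $D_n/F$ is an FC-group, $D_n$ is
FC-hypercentral. So $\psi$ is canonical on $D_n$ by Lemma~\ref{lem:hyper}.

Since $D_1=R$, it remains to show that if $\psi$ is canonical on $D_{i+1}$, then it is
canonical on $D_i$. Put $\bar A=A_i/A_{i+1}$ and $\bar C=C_i/A_{i+1}$. For $c\in\bar C$ the
set
\[
S_c=\{[a,c]:a\in\bar A\}
\]
is finite by definition of $C_i$. It depends only on the coset $c\bar A$, because $\bar A$
is abelian. That coset has finitely many conjugates, since $\bar C/\bar A\le D_i/A_i$. Hence
$\bigcup_{h\in\bar C}S_{hch^{-1}}$ is a finite conjugation-invariant subset of $\bar C$.
This proves that
\[
[\bar A,\bar C]\subseteq\Delta(\bar C).
\]
Therefore $\bar A\subseteq\Delta_2(\bar C)$, and then $\bar C=\Delta_3(\bar C)$. By
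Lemma~\ref{lem:hyper} with $K=C_i$ and $P=A_{i+1}$, the state $\psi$ is canonical on $C_i$,
and in particular on $A_i$. Each $g\in D_i\setminus C_i$ has infinitely many
$A_i$-conjugates, all in $gA_i$. So $\psi$ is canonical on $D_i$ by Lemma~\ref{lem:Bessel}.
\end{proof}

\begin{prop}\label{prp:average}
Let $H$ be admissible, and let $\psi$ be a state of $C^*_r(H;\Sigma)$ that agrees with
$\tau$ on $\Cc(H;\Sigma)$. Then $\tau$ belongs to the weak$^*$-closed convex hull $\Psi$ of
$\{\psi(u^*\,\cdot\,u):u\in\wt H\}$.
\end{prop}
\begin{proof}
Conjugation by $\wt H$ preserves $\Cc(H;\Sigma)$ and $\tau$, so every member of $\Psi$
agrees with $\tau$ on $\Cc(H;\Sigma)$. The amenable group $R$ fixes a point $\psi_1$ of
$\Psi$. By Proposition~\ref{prp:radical}, $\psi_1$ is canonical on $R$. So are all its
conjugates, because $R$ is normal.

Take $B$ and $\xi$ as in Theorem~\ref{thm:KK} for $Q=H/R$. For $f\in C(B)$, let $M_f$ act on
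the space of the regular representation by $(M_fv)(g)=f(g\xi)v(g)$. Then
$u^*M_fu=M_{f\circ q(u)}$ for $u\in\wt H$. Extend $\psi_1$ to a state $\rho$ of the algebra
of all bounded operators, and let $\nu$ be the measure $f\mapsto\rho(M_f)$. Choose a net
$(u_j)$ in $\wt H$ with $q(u_j)\nu\to\delta_\xi$, and let $\omega$ be a cluster point of the
states $\rho(u_j^*\,\cdot\,u_j)$. The restriction of $\omega$ to $C^*_r(H;\Sigma)$ lies in
$\Psi$ and is canonical on $R$. Also $\omega(M_f)=f(\xi)$, so each $M_f$ is in the
multiplicative domain of $\omega$. If $q(u)\notin R$, choose $f$ with $f(\xi)=1$ and
$f(q(u)\xi)=0$. Then
\[
\omega(u)=\omega(M_fu)=\omega(uM_{f\circ q(u)})=0.
\]
So $\omega$ restricts to $\tau$.
\end{proof}

We return to a twist $\Sigma$ over a groupoid $\Gg$. To apply
Proposition~\ref{prp:average} at a unit $x$, we need to know that states concentrated at
$x$ come from the reduced algebra of the isotropy group, and that central elements of the
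fibre extend to central elements nearby. Both hold generically.

\begin{lem}\label{lem:generic}
For generic $x\in X$ the following hold, where $H=\Gg^x_x$.
\begin{enumerate}
\item Every state $\varphi$ of $C^*_r(\Gg;\Sigma)$ whose restriction to $C_0(X)$ is
    evaluation at $x$ has the form $\psi\circ\vartheta_x$ for a state $\psi$ of
    $C^*_r(H;\Sigma)$.
\item $\vartheta_x(\Cc(\Gg;\Sigma))$ contains the centre of $\CC[\zal(H);\Sigma]$.
\end{enumerate}
\end{lem}
\begin{proof}
Call a function $a(x)=\sum_{j=1}^nc_jw_j(x)\in\CC[\Ii_x;\Sigma]$ a \emph{local polynomial}
if $c_j\in\QQ+i\QQ$ and each $w_j$ is a product of members of $\Ss$ and their inverses. Its
domain is open, and there are countably many local polynomials. Since $X$ is clopen in
$\Gg$, each function $x\mapsto\tau(a(x))$ is continuous. Hence
\[
x\mapsto\|a(x)\|=\sup_m\tau\big((a(x)^*a(x))^m\big)^{1/2m}
\]
is lower semicontinuous, and so its points of discontinuity form a meagre set. Let $V_a$ be
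the open set on which every $q(w_j(x))$ is defined and lies in $\Dd$, and let $K_a$ be the
set of $x\in V_a$ for which $a(x)$ is central in $\CC[\Dd_x;\Sigma]$. The commutator $b$ of
$a$ with a member of $\Ss$ is a local polynomial, so $\tau(b^*b)$ is continuous. As $\Dd$ is
open, it follows that $K_a$ is closed in $V_a$. So $K_a\setminus\operatorname{int}K_a$ is
nowhere dense.

Thus a generic point $x$ satisfies the conclusion of Lemma~\ref{lem:bundle}, is a point of
continuity of each $\|a(\cdot)\|$ that is defined at $x$, and lies in the interior of each
$K_a$ that contains it. Fix such an $x$.

(1) Let $f\in C_c(\Gg;\Sigma)$. We show that $|\varphi(f)|\le\|f_x\|$. If
$h\in C_c(X,[0,1])$ and $h(x)=1$, then $\varphi(hfh)=\varphi(f)$ and $(hfh)_x=f_x$. The
compact set $\supp f\setminus\Ii$ misses $\Gg^x_x$, so $hfh\in C_c(\Ii;\Sigma)$ once the
support of $h$ is small enough. We may therefore assume that $f\in C_c(\Ii;\Sigma)$.
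Shrinking the support of $h$ further and using~\eqref{eq:fibres}, we obtain
\[
|\varphi(f)|\le\inf_V\sup_{x'\in V}\|f_{x'}\|,
\]
where $V$ runs over the neighbourhoods of $x$. Near $x$ we can write
$f_{x'}=\sum_{j=1}^nc_j(x')t_j(x')$ with $t_j\in\Ss$ and $c_j$ continuous. So, given
$\varepsilon>0$, there is a local polynomial $a$ with $\|f_{x'}-a(x')\|<\varepsilon$ near
$x$. Hence $x'\mapsto\|f_{x'}\|$ is continuous at $x$, and $|\varphi(f)|\le\|f_x\|$. It
follows that $\varphi=\psi\circ\vartheta_x$ for a contractive functional $\psi$. Since
$\psi(1)=1$, it is a state.

(2) The centre of $\CC[\Dd_x;\Sigma]$ is spanned by sums over finite conjugacy classes of
$\wt\Dd_x$. Up to a scalar, such a sum is $a(x)$ for a local polynomial
$a=\sum_jt_jtt_j^{-1}$, where $t,t_j\in\Ss$ take values in $\wt\Dd_x$ at $x$. Then
$x\in K_a$, so $x\in\operatorname{int}K_a$. If $h\in C_c(\operatorname{int}K_a)$ and
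$h(x)=1$, then $ha$ defines a central element of $C_c(\Dd;\Sigma)$ whose fibre at $x$ is
$a(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) Put $A=C^*_r(\Gg;\Sigma)$, and let $J$ be an ideal with $J\cap\Cc=0$. Let $x$ satisfy
the conclusions of Lemmas \ref{lem:bundle} and~\ref{lem:generic}, with $H=\Gg^x_x$
admissible. Since $\Cc$ embeds in $A/J$, the state $\tau\circ\vartheta_x|_\Cc$ extends to a
state $\varphi$ of $A$ that vanishes on $J$. By Lemma~\ref{lem:generic},
$\varphi=\psi\circ\vartheta_x$ for a state $\psi$ that agrees with $\tau$ on
$\Cc(H;\Sigma)$.

Because $H=\Ii_x$, each $u\in\wt H$ equals $f_x$ for some $f\in C_c(\Ii;\Sigma)$. So
by~\eqref{eq:fibres} the space $\vartheta_x(J)$ is invariant under conjugation by $\wt H$.
Hence all conjugates of $\psi$ vanish on it, and by Proposition~\ref{prp:average} so does
$\tau$. That is, $E(a)(x)=0$ for all $a\in J$. This holds for a dense set of $x$, so
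$E(J)=0$. Since $E$ is faithful, $J=0$.

(2) Suppose that the action is minimal and that $J$ is a nonzero ideal. By~(1) and
Lemma~\ref{lem:action}, $J$ contains $\Cc$, and hence an approximate identity. So $J=A$.
Conversely, a nonempty proper invariant open set $W$ gives a nonzero proper ideal $J_W$.

(3) By~(1) and Lemma~\ref{lem:action}, two nonzero ideals with zero intersection give
disjoint nonempty invariant open sets. Conversely, if $W$ and $W'$ are such sets, then
$J_WJ_{W'}=J_W^*J_{W'}=0$.
\end{proof}

For groups, the same action also governs the traces.

\begin{cor}\label{cor:groups}
Let $\Sigma$ be a twist over an admissible group $G$. Then $C^*_r(G;\Sigma)$ is simple if
and only if $G$ acts minimally on the compact space $Y(G;\Sigma)$. It has a unique tracial
state if and only if this action has a unique invariant probability measure.
\end{cor}
\begin{proof}
The first assertion is Theorem~\ref{thm:main}(2). Every tracial state restricts to an
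invariant measure on $Y$. By Proposition~\ref{prp:average}, the only tracial state with the
same restriction as $\tau$ is $\tau$ itself. So it suffices to extend each invariant measure
$\mu$ to a trace. Extend $\mu$ to a state of $C^*_r(\zal(G);\Sigma)$, and average over the
amenable group $\zal(G)$ to obtain a trace $\rho$ extending $\mu$. The first paragraph of
the proof of Proposition~\ref{prp:radical} shows that $\rho$ is determined by $\mu$, so
$\rho$ is $G$-invariant. Its composition with the canonical expectation from
$C^*_r(G;\Sigma)$ is a $G$-invariant state, and hence a trace.
\end{proof}

\section{An algebraic criterion for solvable linear groups}\label{s:linear}

A twist over $G$ satisfies \emph{Kleppner's condition} if every $u\in\wt G$ with
$q(u)\in\Delta(G)\setminus\{1\}$ is conjugate to $zu$ for some $z\in\TT\setminus\{1\}$. By
an \emph{almost normal splitting} we mean an infinite subgroup $S\le\wt G$ such that
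$S\cap\TT=\{1\}$ and the normaliser of $S$ has finite index in $\wt G$.

\begin{thm}\label{thm:linear}
Let $G$ be a countable virtually solvable group that is linear over some field, and let
$\Sigma$ be a twist over $G$. The following are equivalent:
\begin{enumerate}
\item $C^*_r(G;\Sigma)$ is simple;
\item $C^*_r(G;\Sigma)$ has a unique tracial state;
\item $\Sigma$ satisfies Kleppner's condition and has no almost normal splitting.
\end{enumerate}
\end{thm}

We prove two of the implications now, and the third after a lemma.

\begin{proof}[Proof of (2)$\Rightarrow$(1) and (1)$\Rightarrow$(3)]
Put $A=C^*_r(G;\Sigma)$. If $J$ is a proper ideal, then averaging a state of $A/J$ over the
amenable group $G$ gives a trace that vanishes on $J$. Under~(2) this is the faithful trace
$\tau$, so $J=0$.

If Kleppner's condition fails at $u$, then the sum of the conjugates of $u$ is a nonscalar
central element, so $A$ is not simple. Suppose instead that $S$ is an almost normal
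splitting. Passing to a subgroup of finite index, we may assume that $S$ is a normal
subgroup of $\wt G_1$, where $G_1$ is normal of finite index $m$ in $G$. Since $G_1$ is
amenable, the regular representation for the twist $\wt G_1/S$ over $G_1/q(S)$ defines a
representation of $C^*_r(G_1;\Sigma)$. Its kernel $I$ is a proper ideal containing $1-u$ for
every $u\in S$. Let $I_0$ be the intersection of the conjugates of $I$ by $m$ coset
representatives for $\wt G/\wt G_1$. For distinct $u_1,\dots,u_k\in S$, the element
$a=1-\frac1k\sum_ju_j$ of $I$ satisfies $\|a\|\le2$ and $\|1-a\|_2=k^{-1/2}$, where
$\|b\|_2^2=\tau(b^*b)$. The product of the $m$ corresponding conjugates of $a$ lies in
$I_0$, and tends to $1$ in $\|\cdot\|_2$ as $k\to\infty$. So $I_0$ is a nonzero proper
$G$-invariant ideal. The expectation onto $C^*_r(G_1;\Sigma)$ maps the ideal $\clsp\,I_0A$
into $I_0$, so $A$ is not simple.
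\end{proof}

For the remaining implication, embed $G$ in $\mathrm{GL}_n(\KK)$ with $\KK$ algebraically
closed, and give all its subgroups the relative Zariski topology. We use the following
standard facts \cite[Chapter~5]{Weh}. The identity component $K^\circ$ of a subgroup $K$ has
finite index. Centralisers are closed, and a connected group has no proper closed subgroup
of finite index. Commutator subgroups of connected groups, and products of connected normal
subgroups, are connected. A connected virtually solvable group is triangularisable.

So we may assume that $G_0=G^\circ$ is upper triangular. Write $C_K(U)$ for the centraliser
of $U$ in $K$, and put
\[
U=[G_0,G_0]\quad\text{and}\quad N=U\cdot C_{G_0}(U)^\circ.
\]
The group $U$ is unitriangular, and $C_{G_0}(U)$ is nilpotent of class at most two. So $N$
is a connected nilpotent normal subgroup of $G$, and $G_0/N$ is abelian. Let $M$ be the
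image in $G$ of the centraliser of $\wt N$ in $\wt G$.

\begin{lem}\label{lem:unipotent}
If $\Sigma$ has no almost normal splitting, then $M\subseteq\Delta_\infty(G)$.
\end{lem}
\begin{proof}
Since $M\subseteq C_G(U)$, the subgroup $M_0=M\cap N$ has finite index in $M$. Its preimage
$\wt M_0$ is the centre of $\wt N$, and $\wt G_0$ acts on $\wt M_0$ through the abelian
group $G_0/N$. For $1\le j\le n$, let $M_j$ consist of the unitriangular elements of $M_0$
whose first $j-1$ superdiagonals vanish. Then $M_n=1$, and $G_0$ acts trivially on
$M_0/M_1$. For $1\le j<n$, the $j$th superdiagonal embeds $M_j/M_{j+1}$ equivariantly in
$\KK^{n-j}$, on which $G_0$ acts by diagonal matrices.

Fix $g\in G_0$, and consider the endomorphism $T(m)=gmg^{-1}m^{-1}$ of $M_0$. By the previous
paragraph, an element of $M_j/M_{j+1}$ that is killed by a power of $T$ is killed by $T$.
Hence
\begin{equation}\label{eq:Fitting}
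\ker T^{n+1}=\ker T^n.
\end{equation}
The same formula defines an endomorphism $\wt T$ of $\wt M_0$, which kills $\TT$ and
commutes with the action of $\wt G_0$. So $S=\wt T^{n+1}(\wt M_0)$ is normal in $\wt G_0$.
If $\wt T^{n+1}(u)\in\TT$, then $\wt T^n(u)\in\TT$ by~\eqref{eq:Fitting}, and so
$\wt T^{n+1}(u)=1$. Thus $S\cap\TT=\{1\}$, and by hypothesis $S$ is finite. The finite
normal subgroup $q(S)$ of the connected group $G_0$ is central. So $T^{n+2}$ is trivial, and
hence $T$ kills each $M_j/M_{j+1}$.

As $g$ was arbitrary, $M_0$ lies in the $n$th term of the upper central series of $G_0$.
This term is contained in $\Delta_n(G)$, because $G_0$ is normal of finite index. Since $M$
is normal in $G$ and $M/M_0$ is finite, $M\subseteq\Delta_{n+1}(G)$.
\end{proof}

\begin{proof}[Proof of (3)$\Rightarrow$(2)]
Let $\psi$ be a tracial state. By Kleppner's condition it is canonical on $\Delta(G)$. By
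Lemmas \ref{lem:hyper} and~\ref{lem:unipotent} it is therefore canonical on $M$. If
$q(u)\in C_G(N)\setminus M$, then some element of $\wt N$ conjugates $u$ to $zu$ with
$z\ne1$, so $\psi(u)=0$. Thus $\psi$ is canonical on $C_G(N)$. Since $N$ is connected, every
$g\notin C_G(N)$ has infinitely many $N$-conjugates. In particular
$\Delta(N)\subseteq C_G(N)$, so $\psi$ is canonical on the nilpotent group $N$ by
Lemma~\ref{lem:hyper}. Now Lemma~\ref{lem:Bessel} gives $\psi(u)=0$ whenever
$q(u)\notin C_G(N)$. So $\psi=\tau$.
\end{proof}

\begin{rmk}\label{rmk:polycyclic}
Virtually polycyclic groups are linear, and their twisted $C^*$-algebras have finite nuclear
dimension \cite[Theorem~A]{EW}. For an infinite amenable group, a twisted group algebra is
selfless if and only if it has finite nuclear dimension and a unique trace
\cite[Proposition~2.3]{Om}. So for infinite virtually polycyclic $G$, the conditions of
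Theorem~\ref{thm:linear} are also equivalent to selflessness of $C^*_r(G;\Sigma)$.
\end{rmk}

\section{Higher-rank graphs and crossed products by quasifree actions}\label{sec:CP}

Let $\Lambda$ be a row-finite $k$-graph with no sources, with infinite-path space
$\Lambda^\infty$ and groupoid $\Gg_\Lambda$. We use the notation of \cite{KPS}.

Suppose first that $\Lambda$ is cofinal. By \cite[Corollary~2.2 and Proposition~3.1]{KPS},
we have $\Ii=\Lambda^\infty\times\Per(\Lambda)$, and each twisted algebra of $\Lambda$ comes
from a cocycle $\sigma$ on $\Gg_\Lambda$ that restricts to a fixed bicharacter $\omega$ on
every fibre of $\Ii$. Then $\Dd=\Ii$ and $\Zz=\Lambda^\infty\times Z_\omega$.
Proposition~\ref{prp:compute} identifies $Y$ with $\Lambda^\infty\times\widehat{Z}_\omega$,
and $\gamma$ acts on the second coordinate as multiplication by the conjugate of the
character $r^\sigma_\gamma|_{Z_\omega}$. So Theorem~\ref{thm:main}(2) specialises to
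\cite[Theorem~3.4]{KPS}.

Now let $\Gamma$ be a group and let $\phi:\Lambda\to\Hom(\Gamma,\TT)$ be a functor. It
extends to a continuous $1$-cocycle $\tilde\phi$ on $\Gg_\Lambda$, and defines a quasifree
action $\beta_g(s_\lambda)=\phi(\lambda)(g)s_\lambda$ of $\Gamma$ on $C^*(\Lambda)$. Let
$\omega$ be a $2$-cocycle on $\Gamma$, let $u_g$ be the canonical unitaries of
$C^*_r(\Gamma,\omega)$, and let $Y_\omega$ be the compact $\Gamma$-space of the
corresponding twist. For $\chi\in\Hom(\Gamma,\TT)$, the automorphism
$u_g\mapsto\chi(g)u_g$ preserves $C(Y_\omega)$. We write $\chi\cdot y$ for the composition
of $y\in Y_\omega$ with it. The next result is \cite[Theorem~5.1(3)]{KPS} when
$\Gamma=\ZZ^l$.

\begin{thm}\label{thm:quasifree}
Suppose that $\Lambda$ is aperiodic and that $\Gamma$ is admissible. Then the reduced
twisted crossed product $C^*(\Lambda)\rtimes_{\beta,\omega,r}\Gamma$ is simple if and only
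if
\[
\big\{\big(r(\gamma),\,\tilde\phi(\gamma)\cdot(g\cdot y)\big):
    \gamma\in\Gg_\Lambda,\ s(\gamma)=x,\ g\in\Gamma\big\}
\]
is dense in $\Lambda^\infty\times Y_\omega$ for all $x\in\Lambda^\infty$ and
$y\in Y_\omega$.
\end{thm}
\begin{proof}
Give $\Gg=\Gg_\Lambda\times\Gamma$ the twist $\Sigma$ defined by the cocycle
\[
((\gamma,g),(\eta,h))\mapsto\tilde\phi(\eta)(g)\,\omega(g,h).
\]
Then $C_c(\Gg;\Sigma)$ is the dense subalgebra of the crossed product spanned by the $fu_g$
with $f\in C_c(\Gg_\Lambda)$. This identification intertwines the faithful expectations of
the two completions onto $C_0(\Lambda^\infty)$, so the crossed product is
$C^*_r(\Gg;\Sigma)$.

By aperiodicity $\Ii=\Lambda^\infty\times\Gamma$, so the generic isotropy group is $\Gamma$
and $\Dd=\Lambda^\infty\times\zal(\Gamma)$. The cocycle restricts to $\omega$ on each fibre
of $\Ii$, so $\Cc=C_0(\Lambda^\infty)\otimes C(Y_\omega)$. For $n\in C_c(\Gg_\Lambda)$ we
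have $n^*u_gn=n^*\beta_g(n)u_g$. So~\eqref{eq:action} shows that the displayed set is the
orbit of $(x,y)$, and Theorem~\ref{thm:main}(2) applies.
\end{proof}

\section{Examples}\label{sec:examples}

For abelian $\Gamma$, a suitable quasifree action can compensate for a degenerate cocycle
\cite[Section~6]{KPS}. Our first example shows that this can be impossible for nonabelian
$\Gamma$.

\begin{example}
Let $\Gamma=\langle a,b\rangle$ be the discrete Heisenberg group, and let $z=[a,b]$. Then
$\zal(\Gamma)=\langle z\rangle$, so $Y_\omega$ is a circle for every $\omega$. There are
scalars $\mu,\nu\in\TT$ with $u_au_z=\mu u_zu_a$ and $u_bu_z=\nu u_zu_b$, and $\Gamma$ acts
on $Y_\omega$ through the rotations by $\mu$ and $\nu$. Every character of $\Gamma$ kills
$z$, and so acts trivially on $Y_\omega$. Hence, for $\Lambda$ aperiodic and cofinal,
$C^*(\Lambda)\rtimes_{\beta,\omega,r}\Gamma$ is simple if and only if $\mu$ or $\nu$ has
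infinite order, regardless of $\phi$.
\end{example}

The next example is nonamenable, and Kleppner's condition gives no information about it.

\begin{example}
Let $\Gamma_0\le\mathrm{SL}_2(\ZZ)$ be nonamenable and contain $-1$, and let $\Sigma$ be any
twist over $G=\ZZ^2\rtimes\Gamma_0$. Here $\Delta(G)=1$, while $R=\ZZ^2\rtimes\{\pm1\}$ and
$\zal(G)=\ZZ^2$. Let $e^{2\pi i\theta}$ be the commutator of lifts of the two generators of
$\ZZ^2$. If $\theta$ is irrational, then $Y$ is a point. If $\theta$ is rational, then by
Proposition~\ref{prp:compute} the space $Y$ is a two-torus on which $G$ acts affinely
through $\Gamma_0$. The central element $-1$ of $\Gamma_0$ has exactly four fixed points,
and they form an invariant set. So $C^*_r(G;\Sigma)$ is simple if and only if it has a
unique trace, if and only if $\theta$ is irrational.
\end{example}

Finally, we show that some hypothesis on the isotropy is needed, even for torsion-free
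elementary amenable groups and the trivial twist.

\begin{example}\label{ex:sharp}
Let $H$ be McLain's group of unitriangular rational matrices, indexed by the ordered set
$\QQ$, with finitely many nonzero off-diagonal entries. It is torsion-free, nonabelian and
locally nilpotent, and has no nontrivial proper characteristic subgroup \cite{McLain}. So
$\zal(H)=1$ and $Y$ is a point. But $H$ is amenable, so $C^*_r(H)$ has a character and is
not simple.
\end{example}

\end{document}
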